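\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bS}{\mathbb S}
\newcommand{\bT}{\mathbb T}
\newcommand{\cI}{\mathcal I}
\newcommand{\id}{\operatorname{id}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\interior}{\operatorname{int}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\emptyset}{\varnothing}

\begin{document}

\title[The Sobolev threshold for wild involutions]{Where Bing and Sobolev part ways}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $W^{1,p}(\bS^3,\bS^3)$ contains a wild involution if and only if $p\le 2$. For $p>2$, every finite group of $W^{1,p}$-homeomorphisms of a closed $3$-manifold is conjugate to a group of diffeomorphisms. In particular, quasiconformal reflections of $\bS^3$ are tame.
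\end{abstract}

\maketitle

\section{Introduction}

An \emph{involution} of $\bS^3$ is a homeomorphism $f\ne\id$ with $f\circ f=\id$. P.A.\;Smith \cite{Smith} showed that its fixed point set, when not empty, is a topological sphere of dimension at most two. The involution is \emph{wild} if no homeomorphism of $\bS^3$ carries this sphere onto a standard one, and \emph{tame} otherwise. Smooth involutions are tame. Continuous ones need not be: Bing \cite{Bing} found an orientation-reversing involution fixing a wild $2$-sphere, and Montgomery and Zippin \cite{MZ} an orientation-preserving one fixing a wild circle.

How much regularity is compatible with wildness? Heinonen and Semmes \cite[Question 26]{HS} asked whether a quasiconformal reflection can be wild; see \cite{DPT} for a recent survey. Onninen and Pankka \cite{OP} constructed wild involutions in $W^{1,p}$ for every $p<2$ and asked what happens for $p\ge2$. In the opposite direction, Grillet \cite{Grillet} proved that finite cyclic actions by $(1+\frac1{4000})$-bilipschitz maps on closed $3$-manifolds are smoothable. Freedman and Starbird \cite{FS} proved that no conjugate of Bing's particular involution is H\"older continuous. Hamilton has announced that quasiconformal reflections are tame, but according to \cite{Grillet} the proof seems to be unpublished.

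We answer the question of Onninen and Pankka for all exponents.

\begin{theorem}\label{thm:main}
Let $1\le p\le\infty$. There is a wild involution in $W^{1,p}(\bS^3,\bS^3)$ if and only if $p\le2$. For $p=2$ there are both orientation-preserving and orientation-reversing examples.
\end{theorem}

The threshold can be located exactly. Let $\Phi\colon[0,\infty)\to(0,\infty)$ be non-decreasing. A homeomorphism $f$ of a closed Riemannian manifold belongs to $W^{1,\Phi}$ if $f\in W^{1,1}$ and $\Phi(|Df|)$ is integrable. What matters is Calder\'on's condition \cite{Calderon}
\begin{equation}\label{eq:C}
\int_1^\infty\frac{t}{\Phi(t)}\,dt<\infty .
\end{equation}

\begin{theorem}\label{thm:tame}
Suppose that \eqref{eq:C} holds. Every finite group of $W^{1,\Phi}$-homeomorphisms of a closed connected $3$-manifold $M$ is topologically conjugate to a group of diffeomorphisms. If $M=\bS^3$, it is conjugate to a subgroup of $O(4)$.
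\end{theorem}

\begin{theorem}\label{thm:wild}
Suppose that \eqref{eq:C} fails. Then $W^{1,\Phi}\cap W^{1,2}$ contains wild involutions of $\bS^3$ of both orientation types.
\end{theorem}

Thus a wild involution may have $|Df|^2\log(e+|Df|)$ integrable, but not $|Df|^2\log^a(e+|Df|)$ for any $a>1$.

The idea behind Theorem \ref{thm:tame} is as follows. We wish to move a disc off the fixed point set $\Sigma$. Condition \eqref{eq:C} lets us surround the relevant part of $\Sigma$ by a barrier, each piece of which is tied to $\Sigma$ by a curve whose images under the group are all short. On average, these curves cross few of the parallel translates of the disc. A weighted form of the equivariant Dehn's lemma replaces the translates by a stack of discs which are disjoint from their images, essentially without increasing the average number of crossings. A curve which starts on $\Sigma$ and crosses few discs cannot reach the middle of the stack, so the middle disc avoids the barrier.

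This argument rests on the least area discs of Meeks and Yau \cite{MY81,MY82} and on Pardon's approximation theorem \cite{Pardon}. Comparing lengths with intersection numbers of discs is familiar from the work on Bing's decomposition by Freedman and Skora \cite{FSk}, Semmes \cite{Semmes}, and Freedman and Starbird \cite{FS}. For Theorem \ref{thm:wild} we combine Bing's shrinking argument \cite{Bing} with twist maps as in \cite{OP}, and spread each twist over many scales.

\subsection{Connection to the Smith conjecture}

Quasiconformal maps of $\bS^3$ belong to $W^{1,3}$. Theorem \ref{thm:tame} therefore gives the Smith conjecture in the quasiconformal category, and a negative answer to the question of Heinonen and Semmes.

\begin{corollary}
Every finite group of quasiconformal homeomorphisms of $\bS^3$ is topologically conjugate to a subgroup of $O(4)$. In particular, quasiconformal and bilipschitz involutions of $\bS^3$ are tame.
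\end{corollary}

Theorem \ref{thm:tame} also removes from Grillet's theorem the restrictions on the bilipschitz constant and on the group. This is the Lipschitz case, for closed manifolds, of the Gap Conjecture in \cite{FS}. That conjecture concerns all subexponential moduli of continuity, and we do not settle it in general.

\section{Topological preliminaries}

Throughout, $M$ is a closed connected smooth $3$-manifold and $G$ is a finite group. We write $GA=\bigcup_{h\in G}hA$. A \emph{disc} is smoothly embedded, and a \emph{singular disc} is a piecewise smooth map of the closed $2$-disc. We use freely the loop theorem \cite{Hempel} and the triangulation and approximation theorems of Bing and Moise \cite{Bing54,MoiseBook}. We also need the following results.

\begin{itemize}
\item[(T1)] The fixed point set of a homeomorphism of prime order of a connected $3$-manifold is a topological manifold with components of dimension at most two. Along a $2$-dimensional component the map reverses the local orientation (Smith theory; see \cite{Pardon}).
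\item[(T2)] Every continuous action of $G$ on $M$ is a uniform limit of smooth actions. If it is smooth near a closed invariant set, the approximations may be taken to agree with it there \cite{Pardon}.
\item[(T3)] Let $\Sigma$ be a topological surface or curve which is a closed subset of a $3$-manifold. Suppose that every sufficiently small neighbourhood $U$ of any $x\in\Sigma$ contains a neighbourhood $V$ of $x$ such that loops in $V\setminus\Sigma$ are null-homotopic in $U\setminus\Sigma$. For a curve, this is required only of loops which are null-homologous in $U\setminus\Sigma$. Then $\Sigma$ is locally flat (\cite{Bing61} for surfaces; \cite{Cannon,Nicholson} for curves).
\item[(T4)] An action of $G$ on $M$ is conjugate to a smooth action if it is locally linear \cite{KL}, or if $G$ is cyclic and each element has a tame fixed point set \cite{Moise,KL}. Here \emph{tame} means ambiently homeomorphic to a polyhedron.
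\item[(T5)] Smooth actions of $G$ on $\bS^3$ are smoothly conjugate to orthogonal ones \cite{DL}. By capping off boundary spheres, it follows that smooth actions on the closed $3$-ball are conjugate to orthogonal ones, and that smooth actions on $\bS^2\times[0,1]$ preserving both ends are conjugate to products.
\end{itemize}

\subsection{Linear balls}

In view of (T5), we call an invariant smooth closed $3$-ball of a smooth action a \emph{linear ball}.

\begin{lemma}\label{lem:ball}
Let $G$ act continuously on $M$ and fix $y$, and let $U$ be a neighbourhood of $y$. There is a neighbourhood $V$ of $y$ such that every smooth action sufficiently close to the given one has a linear ball $B$ with $V\subset\interior B$ and $B\subset U$.
\end{lemma}

\begin{proof}
In a chart, choose round closed balls $B_1\subset B_2\subset B_3\subset U$ centred at $y$ such that $GB_i\subset\interior B_{i+1}$ for $i=1,2$ and $GB_3$ lies in the chart. These inclusions persist for nearby actions, and $GB_1$ remains connected. For such a smooth action, take a compact invariant $3$-manifold $W\subset B_3\setminus GB_1$ containing $\partial B_2$.

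By the equivariant sphere theorem \cite{MY80,Dunwoody}, $\pi_2(W)$ is generated as a $\pi_1(W)$-module by an invariant family of disjoint embedded spheres. Since $\partial B_2$ encloses $y$, so does one of these spheres. It bounds a ball $B$ with $GB_1\subset\interior B$ and $B\subset B_3$. For $h\in G$ the balls $B$ and $hB$ are nested, and they are equal because $h$ has finite order. Take $V=B_1$.
\end{proof}

\subsection{Dehn's lemma with weights}

Let $G$ act smoothly on a compact orientable $3$-manifold $W$, and let it permute freely a finite family of disjoint, properly embedded smooth arcs. Let $\mathcal A$ be the set of orbits of arcs. For a singular disc $\Delta$ transverse to the arcs, the vector $\nu(\Delta)\in\R^{\mathcal A}$ records the number of intersections of $\Delta$ with each orbit.

\begin{lemma}\label{lem:weights}
Let $\gamma\subset\partial W$ be a smooth Jordan curve which misses the arcs and the curves $h\gamma$, $h\ne1$. Let $\Delta_1,\dots,\Delta_n$ be singular discs in $W$ bounded by $\gamma$ and transverse to the arcs, and let $\eps>0$. Then there are properly embedded discs $E_1,\dots,E_N$, $N\ge2$, bounded by nearby parallel copies of $\gamma$, such that the discs $hE_l$, $h\in G$, $1\le l\le N$, are pairwise disjoint and, in each coordinate,
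\begin{equation}\label{eq:weights}
\frac1N\sum_{l=1}^N\nu(E_l)\le\frac1n\sum_{k=1}^n\nu(\Delta_k)+\eps .
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathcal E$ be the family of properly embedded discs $E$ with boundary $\gamma$ which are transverse to the arcs and disjoint from $hE$ for $h\ne1$.

\emph{One weight.} We first show that, for $\mu\in[0,\infty)^{\mathcal A}$ and $\Delta=\Delta_k$,
\begin{equation}\label{eq:one}
\inf_{E\in\mathcal E}\langle\mu,\nu(E)\rangle\le\langle\mu,\nu(\Delta)\rangle .
\end{equation}
Choose, equivariantly, disjoint tubes $\bar B^2\times\alpha$ around the arcs $\alpha$, with projections $\pi_\alpha$ to $\bar B^2$. Take them so thin that they miss $\gamma$ and that $\Delta$ meets them in sheets which project diffeomorphically. Fix an invariant metric $\sigma_0$ and a function $0\le\varphi\in C_c^\infty(B^2)$ of integral one. Writing $\mu_\alpha$ for the weight of the orbit of $\alpha$, consider the invariant metric
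\[
\kappa\sigma_0+\sum_\alpha\mu_\alpha\,\pi_\alpha^*\bigl(\varphi\,|dx|^2\bigr),\qquad\kappa>0 .
\]
Multiply it by an invariant function with values in $[1,1+\kappa]$ whose outward normal derivative is so large that $\partial W$ becomes strictly convex. As $\kappa\to0$, the area of $\Delta$ tends to $\langle\mu,\nu(\Delta)\rangle$.

We use the theorem of Meeks and Yau \cite{MY82,MY81}: in a compact $3$-manifold with strictly convex boundary, each null-homotopic smooth Jordan curve in the boundary bounds a singular disc of least area; every such disc is properly embedded; and such discs with disjoint boundaries are disjoint. Thus a least area disc $E$ bounded by $\gamma$ is embedded and disjoint from its translates. By the area formula,
\[
\operatorname{Area}(\Delta)\ge\operatorname{Area}(E)\ge\int_{B^2}\varphi(x)\sum_\alpha\mu_\alpha\,\#\bigl(E\cap\pi_\alpha^{-1}(x)\bigr)\,dx .
\]
Hence the sum is at most $\operatorname{Area}(\Delta)$ for some common regular value $x\in B^2$ of the maps $\pi_\alpha|_E$. An equivariant diffeomorphism supported in the tubes takes each $\pi_\alpha^{-1}(x)$ to $\alpha$, and takes $E$ to a member of $\mathcal E$. Letting $\kappa\to0$ gives \eqref{eq:one}.

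\emph{All weights.} By \eqref{eq:one}, no linear functional strictly separates $\frac1n\sum_k\nu(\Delta_k)$ from the closure of the convex set $\operatorname{conv}\nu(\mathcal E)+[0,\infty)^{\mathcal A}$. So the vector lies in this closure. Approximating the coefficients of a convex combination by rationals, we find $E_1,\dots,E_N\in\mathcal E$, with repetitions allowed and $N\ge 2$, which satisfy \eqref{eq:weights}.

\emph{Disjointness.} These discs project to embedded discs in the orbit manifold of the free part of $W$. There we move their boundaries to disjoint parallel curves, and make the discs disjoint one at a time. Suppose that the first $l-1$ are disjoint, and put the next one in general position. We obtain an immersion of a union of discs with finitely many double circles, which miss the arcs, and with no triple points.

Each double circle has two preimage circles, and these bound subdiscs. If the subdiscs are disjoint, exchange them. If they are nested, cut out the annulus between the two circles and glue it back with its ends interchanged. After rounding corners we again have an immersed union of discs, with the same boundary, the same intersections with the arcs, and one double circle fewer. So the process ends with disjoint embedded discs. Lift each of them so that its boundary is the chosen parallel copy of $\gamma$. The sum $\sum_l\nu(E_l)$ has not changed.
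\end{proof}

\section{Barriers with short images}\label{sec:barrier}

In this section and the next, $\Phi$ satisfies \eqref{eq:C}, $G$ is a group of $W^{1,\Phi}$-homeomorphisms of $M$ of prime order, and $\Sigma$ is its fixed point set. We fix a chart $\R^3\subset M$ which contains $G\bar B^3$, where $B^3$ is the unit ball, and an invariant open set $O\subset B^3$. Every sufficiently small invariant neighbourhood of a point of $\Sigma$ is of this kind.

Let $\rho$ be a Borel representative of $\max_{h\in G}|Dh|$ in this chart. After replacing $\Phi(t)$ by $\Phi(t/C)$, which does not affect \eqref{eq:C}, we have $\Phi(\rho)\in L^1(O)$. For $H\subset O$ we put
\[
\ell(H)=\sum_{h\in G}\mathcal H^1(hH).
\]
A plane $\Pi$ is \emph{regular} if every $h|_{\Pi\cap O}$ is in $W^{1,1}_{\rm loc}$, with gradient at most $\rho$ almost everywhere. Almost every plane of a parallel family is regular. On almost every segment $e\subset O$ of a regular plane, each $h$ is absolutely continuous and $\mathcal H^1(he)\le\int_e\rho$.

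\subsection{Random chains}

Let $a,b\in\Pi$ and $|a-b|\le s$. For $k\ge0$, choose independent, uniformly distributed points $a_k\in\Pi\cap B(a,2^{-k}s)$ and $b_k\in\Pi\cap B(b,2^{-k}s)$. The polygonal path through $\dots,a_1,a_0,b_0,b_1,\dots$, together with its limit points $a$ and $b$, is a \emph{random chain} from $a$ to $b$. The following is a form of Calder\'on's estimate.

\begin{lemma}\label{lem:chain}
Given $\Lambda,\eps>0$, the following holds for all sufficiently small $s$. If $\Pi$ is regular, $S=\Pi\cap B(a,2s)\subset O$, and $\int_S\Phi(\rho)\le\Lambda$, then a random chain $H$ from $a$ to $b$ satisfies $\mathbb E\,\ell(H)<\eps$.
\end{lemma}

\begin{proof}
The expected integral of $\rho$ over $[a_k,a_{k+1}]$ is at most $C2^ks^{-1}\int_{\Pi\cap B(a,2^{-k}s)}\rho$, and similarly for the other segments. Summing,
\[
\mathbb E\,\ell(H)\le C\int_S\rho(w)\bigl(|w-a|^{-1}+|w-b|^{-1}\bigr)\,dw .
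\]
For a planar set $A$ we have $\int_A|w-a|^{-1}dw\le C|A|^{1/2}$. Let $A_k=S\cap\{2^k\le\rho<2^{k+1}\}$. For every $k_0$, the Cauchy--Schwarz inequality gives
\[
\mathbb E\,\ell(H)\le C2^{k_0}s+C\sum_{k\ge k_0}2^k|A_k|^{1/2}
\le C2^{k_0}s+C\Lambda^{1/2}\Bigl(\sum_{k\ge k_0}\frac{4^k}{\Phi(2^k)}\Bigr)^{1/2}.
\]
The series converges by \eqref{eq:C}. Choose first $k_0$ and then $s$.
\end{proof}

\subsection{The barrier}

Let $D\subset O$ be a round disc in the plane $\{x_3=0\}$ such that $\partial D\cap hD=\emptyset$ for $h\ne1$. Let $D_t=D+te_3$, and let $T$ be the closed $2\tau$-neighbourhood of $\partial D$. We take $\tau>0$ so small that $T$ is a solid torus and that $T\cup\bigcup_{|t|\le\tau}D_t$ lies in $O$ and misses $hT$ for $h\ne1$. In particular $T\cap\Sigma=\emptyset$.

\begin{lemma}\label{lem:barrier}
There are numbers $t_1,\dots,t_n\in(-\tau,\tau)$ and continua $H_1,\dots,H_m\subset O\setminus GT$, each meeting $\Sigma$, whose union $\Gamma$ has the following properties.
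\begin{enumerate}
\item For every $j$, $\ \frac1n\sum_k\#(D_{t_k}\cap GH_j)<\frac12$.
\item If $z\in\Gamma\cap GD_{t_k}$, then $hz\notin\Gamma$ for $h\ne1$. Near $z$, the set $\Gamma$ and each $H_j$ containing $z$ coincide with a segment having $z$ in its interior.
\item There is an open set $O'\subset O$, containing $GT$ and all $GD_{t_k}$, such that any loop in $T$ which bounds a singular disc in $O'\setminus\Gamma$ is null-homotopic in $O\setminus\Sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Levels.} Let $\omega(t)=\int_{O\cap\{x_3=t\}}\Phi(\rho)$. Since $\omega$ is integrable, there are $\Lambda>0$ and a compact set $\cI\subset(-\tau,\tau)$ of positive measure such that, for $t\in\cI$, the plane $\{x_3=t\}$ is regular and
\[
\omega(t)\le\Lambda,\qquad\int_{t-r}^{t+r}\omega\le\Lambda r\quad\text{for all }r>0.
\]
Put $Z=G\bigl(T\cup\bigcup_{t\in\cI}D_t\bigr)$ and $Y=Z\cap\Sigma$. Because $G$ fixes $\Sigma$ pointwise, each point of $Y$ lies on some $D_t$ with $t\in\cI$. Hence
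\begin{equation}\label{eq:morrey}
\int_{O\cap B(y,r)}\Phi(\rho)\le\Lambda r\qquad(y\in Y,\ r>0).
\end{equation}
Let $\eps=|\cI|/10$. Fix $r$ so small that $B(y,20r)\subset O\setminus GT$ for all $y\in Y$, and that Lemma \ref{lem:chain} applies with $40\Lambda$, $\eps$ and $s=7r$.

\emph{Boxes.} Cover $Y$ by finitely many balls $B(y,r)$, $y\in Y$, and fix an orthonormal frame. Around each centre $y$ choose a closed box $Q_y$, with edges parallel to the frame and faces at distances in $(r,2r)$ from $y$, such that each face lies in a regular plane $\Pi$ with
\[
\int_{\Pi\cap B(y,20r)}\Phi(\rho)\le40\Lambda .
\]
By \eqref{eq:morrey} and Chebyshev's inequality, the admissible positions of each face form a set of measure at least $r/2$. Any point of $\partial Q_y$ can be joined to $y$ by at most four chains, each with $\ell<\eps$ and contained in $B(y,20r)$. Indeed, use at most three planes of faces to reach the horizontal plane through $y$, and then use that plane.

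\emph{The grid.} Let $Q$ be the union of the boxes, so that $Y\subset\interior Q$. Choose $\eta>0$ with
\[
2\eta<\dist\bigl(Z,\ (\Sigma\cap\bar B^3\setminus\interior Q)\cup(\R^3\setminus O)\bigr),
\]
and let $O'$ be the open $\eta$-neighbourhood of $Z$. Add planes to those of the faces to form a rectangular grid whose cells have diameter less than $\eta$. Let $\mathcal S$ be the family of closed $2$-cells of the grid which lie in $\partial Q$ and meet $O'$. These cells lie in $O\setminus\Sigma$.

For almost all choices of the planes, each $h$ is absolutely continuous on the edges of these cells. Divide the edges into segments $e_1,\dots,e_m$ with $\ell(e_j)<\eps$. Each $e_j$ lies on the boundary of some $Q_y$. Join an end point of $e_j$ to $y$ by chains as above, and stop at the first point of $\Sigma$. Let $H_j$ be the union of $e_j$ and this path. Then
\begin{equation}\label{eq:short}
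\ell(H_j)<5\eps=|\cI|/2 ,
\end{equation}
and $\Gamma\cap\Sigma$ is finite.

To verify (3), take a singular disc in $O'\setminus\Gamma$ with boundary in $T$, and put it in general position with respect to $\partial Q$. The preimage of $\partial Q$ consists of circles, each of which is mapped into a single cell of $\mathcal S$. Redefine the map inside each outermost circle by a contraction in that cell. The new disc lies in $(O'\setminus\interior Q)\cup\bigcup\mathcal S\subset O\setminus\Sigma$.

\emph{General position.} We make the above choices so that the grid edges and the segments of the chains also satisfy the following conditions.
\begin{itemize}
\item[(a)] Every $h\in G$ is absolutely continuous on each segment $e$.
\item[(b)] For $h\ne1$, almost no point of $e\setminus\Sigma$ is mapped by $h$ to the line containing $e$.
\item[(c)] If two distinct segments $e,e'$ do not lie on a common grid line, then $he\cap e'$ has length zero for all $h\in G$.
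\end{itemize}
This is possible because each condition holds for almost all choices. For (a) this has been noted. For (b), the sets $\{w\notin\Sigma: h(w)-w\text{ is parallel to }v\}$ are disjoint for distinct directions $\pm v$. So only countably many of them have positive measure, in space or in a given plane. We take the frame to avoid the exceptional directions in space, and apply Fubini's theorem. For (c), the rectifiable curve $he$ meets almost every plane of a parallel family in a finite set; this handles two grid lines. It also has zero area in any plane, and so meets almost every ray from a given point of that plane in a set of length zero; this handles the chains. By (a), the roles of $e$ and $e'$ in (c) may be exchanged.

Outside a countable set, $\Gamma$ and the sets $H_j$ are locally segments as in (2). By (b) and (c), the points $z\in\Gamma$ with $hz\in\Gamma$ for some $h\ne1$ form a set of length zero. By (a), the orbit of these exceptional sets has length zero, and so misses $D_t$ for almost every $t$. Thus (2) holds for almost every level $t\in\cI$. Finally, the coarea inequality and \eqref{eq:short} give
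\[
\frac1{|\cI|}\int_\cI\#(D_t\cap GH_j)\,dt\le\frac{\ell(H_j)}{|\cI|}<\frac12
\]
for each $j$. By the law of large numbers, sufficiently many independent random levels $t_k\in\cI$ satisfy (1) and (2).
\end{proof}

\section{Dehn's lemma for Sobolev actions}

We keep the assumptions on $G$ and $O$ from Section \ref{sec:barrier}.

\begin{proposition}\label{prop:Dehn}
Let $D\subset O$ be a disc such that $\partial D\cap hD=\emptyset$ for all $h\ne1$. Then $\partial D$ is null-homotopic in $O\setminus\Sigma$.
\end{proposition}

\begin{proof}
After changing the chart by a diffeomorphism supported in $B^3$, we may assume that $D$ is a round disc in $\{x_3=0\}$. We use the notation of Lemma \ref{lem:barrier}.

\emph{Passing to a smooth action.} The set $P=\Gamma\cap\bigcup_kGD_{t_k}$ is finite and misses $\Sigma$. Choose round closed balls $B_z$, centred at the points $z\in P$, so small that
\begin{itemize}
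\item $\Gamma\cap B_z$ is a diameter $\alpha_z$, and each $H_j$ contains $\alpha_z$ or misses $B_z$;
\item the sets $hB_z$ are pairwise disjoint, lie in $O'\setminus(GT\cup\Sigma)$, and miss $\Gamma$ for $h\ne1$.
\end{itemize}
Choose also points $y_j\in H_j\cap\Sigma$, and closed balls $B_j'\subset O$ centred at them which miss $GT$, all $GD_{t_k}$ and all $GB_z$.

Each $w\in D_{t_k}\cap G\Gamma$ has a unique representation $w=hz$ with $z\in P$. Take a round disc $\delta_w\subset D_{t_k}\cap\interior hB_z$ centred at $w$. The arc $h\alpha_z$ meets $\delta_w$ only at $w$, so its linking number with $\partial\delta_w$ is $0$ or $\pm1$. Hence $h^{-1}(\partial\delta_w)$ is homotopic in $\interior B_z\setminus\alpha_z$ to a constant or to a meridian of $\alpha_z$.

By (T2), choose a smooth action $h\mapsto\tilde h$, with image $\tilde G$, close to the given one. We take it so close that the inclusions and disjointness relations among the above compact sets persist, that $\tilde G\Gamma$ meets $D_{t_k}$ only inside the discs $\delta_w$, and that $\tilde Gy_j\subset B'_j$. We may also assume that $\tilde h^{-1}(\partial\delta_w)$ is homotopic to $h^{-1}(\partial\delta_w)$ in $\interior B_z\setminus\alpha_z$. Then $\partial\delta_w$ bounds a singular disc in $\interior\tilde hB_z$ which meets $\tilde h\alpha_z$ transversally and at most once.

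In $D_{t_k}\setminus\interior T$, replace each $\delta_w$ by this singular disc, and attach an annulus in $\partial T$ leading to the curve $\gamma=D\cap\partial T$. We obtain singular discs $\Delta_k$ with boundary $\gamma$. They meet $\tilde G\Gamma$ only in the interiors of the arcs $\tilde h\alpha_z$, and $\Delta_k$ has at most $\#(D_{t_k}\cap GH_j)$ intersections with $\tilde GH_j$.

Take a thin $\tilde G$-invariant compact smooth neighbourhood of $\tilde G(T\cup\bigcup_k\Delta_k)$ in $O'$, which misses the balls $B_j'$ and has boundary transverse to the arcs $\tilde h\alpha_z$. Remove from it the disjoint open solid tori $\tilde h(\interior T)$, and call the result $W$. Then $W\cap\tilde G\Gamma$ is a finite family of disjoint properly embedded arcs, permuted freely by $\tilde G$. By Lemma \ref{lem:weights} and Lemma \ref{lem:barrier}(1), there are discs $E_1,\dots,E_N\subset W$, bounded by parallel copies of $\gamma$, such that all $\tilde hE_l$ are disjoint and
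\begin{equation}\label{eq:few}
\sum_{l=1}^N\#(E_l\cap H_j)<\frac N2\qquad\text{for every }j.
\end{equation}

\emph{The middle disc.} The discs $E_l$ are meridional discs of the solid torus $(\R^3\cup\{\infty\})\setminus\interior T$. They cut it into $N$ cyclically arranged balls, which we call chambers. Number the discs in cyclic order so that the chamber containing $\infty$ lies between $E_N$ and $E_1$.

Let $C$ be any other chamber and let $h\ne1$. Then $C\subset B^3$, and $C$ and $\tilde hC$ are balls in $\R^3$ with disjoint boundaries. They cannot be nested, since $\tilde h$ has finite order, so they are disjoint. The points $y_j$ and $\tilde hy_j$ lie in the ball $B_j'$, and hence in the same chamber. It follows that every $y_j$ lies in the chamber containing $\infty$.

Let $l=\lceil N/2\rceil$. The continuum $H_j$ contains $y_j$ and misses $T$. If it met $E_l$, it would meet all of $E_1,\dots,E_l$ or all of $E_l,\dots,E_N$, contrary to \eqref{eq:few}. Thus $E_l\subset O'\setminus\Gamma$. By Lemma \ref{lem:barrier}(3), $\partial E_l$ is null-homotopic in $O\setminus\Sigma$. So is $\partial D$, which is homotopic to $\partial E_l$ in $T$.
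\end{proof}

\section{Proof of Theorem \ref{thm:tame}}

\subsection{Groups of prime order}

\begin{proposition}\label{prop:flat}
Suppose that \eqref{eq:C} holds and that $G=\langle f\rangle$ is a group of $W^{1,\Phi}$-homeomorphisms of $M$ of prime order. Then $\Sigma=\Fix(f)$ is locally flat.
\end{proposition}

\begin{proof}
We use the regularity of $G$ only through Proposition \ref{prop:Dehn}. The conclusion of that proposition, for invariant open sets near a fixed point, passes to topological conjugates of $G$. Indeed, the image of a disc under a homeomorphism of $M$ is a uniform limit of discs, and the hypothesis on $D$ is open.

Give $(M\setminus\Sigma)/G$ a smooth structure and lift it to $M\setminus\Sigma$. The identity between the old and the new structure can be approximated by a diffeomorphism which extends by the identity over $\Sigma$. After conjugating by this map, we may assume that $f$ is smooth on $M\setminus\Sigma$. Below, $g$ is the generator of a smooth action close to $G$, to be chosen later, and $\Sigma_g=\Fix(g)$.

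Let $x$ lie in a component of $\Sigma$ of dimension $d\in\{1,2\}$. By Lemma \ref{lem:ball}, there is an open neighbourhood $U_1$ of $x$ which, for each sufficiently close $g$, lies in a linear ball $B'$. Let $U$ be any invariant open neighbourhood of $x$ with $\bar U\subset U_1$, so small that Proposition \ref{prop:Dehn} applies in it. Let $U_2\subset U$ be a compact neighbourhood of $x$. Lemma \ref{lem:ball} gives a neighbourhood $V$ of $x$ and, for each sufficiently close $g$, a linear ball $B$ with $V\subset\interior B$ and $B\subset U_2$.

Let $c$ be a loop in $V\setminus\Sigma$. If $d=1$, assume that $c$ bounds a $2$-chain in $U_1\setminus\Sigma$. By (T3), it suffices to show that $c$ is null-homotopic in $U\setminus\Sigma$.

\emph{A separating surface.} Cover $\Sigma\cap\bar U$ by the interiors of finitely many sets $V_i$, given by Lemma \ref{lem:ball} for neighbourhoods contained in $U_1\setminus Gc$. Choose $\lambda>0$ such that every ball of radius $4\lambda$ centred on $\Sigma\cap\bar U$ lies in some $V_i$. Let $N$ be a compact invariant neighbourhood of $\Sigma$ with smooth boundary, so thin that it misses $Gc$ and that $N\cap\bar U$ lies within $\lambda$ of $\Sigma\cap\bar U$.

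Choose a compact invariant subsurface of $\partial N\cap U$ whose interior $F$ contains $\partial N\cap U_2$, and put
\[
U^*=U\setminus(\partial N\setminus F),\qquad O=U^*\setminus Gc .
\]
These are invariant open sets, $U_2\setminus\partial N\subset U^*$ and $F\subset U^*$, so that $U_2\subset U^*$. The two-sided surface $F$ is closed in $U^*$ and separates $Gc$ from $\Sigma$ in $U^*$.

Compress $F/G$ in $(O\setminus\Sigma)/G$ for as long as possible. As $F$ has finite type, the process stops. By the loop theorem, we obtain an invariant surface $F^*$ such that each component of $F^*/G$ is $\pi_1$-injective in $(O\setminus\Sigma)/G$. This surface still separates $Gc$ from $\Sigma$ in $U^*$. Let $\Xi\subset U\setminus(\Sigma\cup Gc)$ be the compact union of $\bar F$ and the $2$-handles used in the compressions. Every loop in $F^*$ is homotopic in $\Xi$ to a loop in $F$.

By (T2), choose $g$ equal to $f$ outside an invariant neighbourhood of $\Sigma$ which misses $\Xi$, $Gc$ and, if $d=1$, the $2$-chain. Take $g$ so close to $f$ that all the linear balls mentioned above exist, and that every point of $\Sigma\cap\bar U$ is within $\lambda$ of $\Sigma_g$. The latter is possible by Lemma \ref{lem:ball}, since linear balls contain fixed points. The open set $O_g=\bigcap_ig^iO$ contains $F^*$ and $B\setminus Gc$.

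\emph{Each component of $F^*$ is $\pi_1$-injective in $O_g\setminus\Sigma_g$.} Otherwise the loop theorem, applied in the quotient by $g$, gives a disc $D\subset O_g$ which is disjoint from its translates under $g$, and whose boundary projects to an essential curve in $F^*/G$. Since $f^i=g^i$ on $\partial D$, we have $h(\partial D)\cap D=\emptyset$ for $1\ne h\in G$. By Proposition \ref{prop:Dehn}, $\partial D$ is null-homotopic in $O\setminus\Sigma$. This contradicts the choice of $F^*$.

\emph{Two observations.} First, the components of $\partial B\setminus\Sigma_g$ are $\pi_1$-injective in $B'\setminus\Sigma_g$. Indeed, either they are simply connected, or there is a single annulus whose core is a meridian of the axis. Hence any null-homotopy in $B'\setminus\Sigma_g$ of a loop in $\interior B$ can be cut off at $\partial B$, so that it lies in $B\setminus\Sigma_g$. This creates no new intersections with $Gc$.

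Second, every loop in $F$ is homotopic in $B'\setminus(\Sigma_g\cup Gc)$ to a loop in any prescribed neighbourhood of $\Sigma_g$. To see this, divide the loop into paths of diameter less than $\lambda$. From each division point make an excursion, along a shortest segment, almost to $\Sigma_g$ and back. The loop becomes a product of paths, each contained in some $V_i\setminus\Sigma_g$, with end points as close to $\Sigma_g$ as we like. The set $V_i$ lies in a linear ball contained in $U_1\setminus Gc$. In this ball the path can be pushed towards the fixed point set with its end points kept fixed.

Now a thin standard neighbourhood of $\Sigma_g$ in $B'$, with $\Sigma_g$ removed, misses $Gc$ and is a deformation retract of $B'\setminus\Sigma_g$. Therefore a loop in $F^*\cap\interior B$ which is null-homotopic in $B'\setminus\Sigma_g$ is null-homotopic in $B'\setminus(\Sigma_g\cup Gc)$. By the first observation it is null-homotopic in $B\setminus(\Sigma_g\cup Gc)\subset O_g\setminus\Sigma_g$, and hence in $F^*$.

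\emph{Contracting $c$.} If $d=2$, then $g$ reverses the orientation of $B'$, and the components of $B'\setminus\Sigma_g$ are simply connected. If $d=1$, then $c$ is null-homologous in $B'\setminus\Sigma_g$, whose components have abelian fundamental groups. In both cases $c$ is null-homotopic in $B'\setminus\Sigma_g$, and so it bounds a singular disc in $\interior B\setminus\Sigma_g$.

Make this disc transverse to $F^*$. We have just seen that all its intersection loops with $F^*$ are null-homotopic in $F^*$. Capping off the outermost ones in $F^*$ gives a null-homotopy of $c$ in $U^*\setminus\Sigma$.
\end{proof}

\subsection{Arbitrary finite groups}

Let $G$ be as in Theorem \ref{thm:tame}. Let $1\ne h\in G$, and let $f$ be a power of $h$ of prime order. Then $\Fix(h)$ is the fixed point set of a periodic homeomorphism of the locally flat manifold $\Fix(f)$. In dimensions at most two, periodic homeomorphisms are conjugate to smooth ones. So $\Fix(h)$ is locally flat, and hence tame \cite{Bing54}. By (T4), every cyclic subgroup of $G$ is conjugate to a smooth group. This proves the cyclic case, which is all that Theorem \ref{thm:main} requires.

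In general, by (T4) it remains to show that each stabilizer is linear near its fixed point. So suppose that $G$ fixes $x$. By (T1), $G$ acts faithfully near $x$.

\emph{Case 1: $x$ is not isolated in $\Fix(G)$.} Apply (T2) and Lemma \ref{lem:ball} at $x$, and then to disjoint smaller neighbourhoods of $x$ and of a nearby fixed point. We find an approximating action which is faithful and orthogonal on a ball and has two fixed points in it. Hence the subgroup $G^+$ preserving the orientation at $x$ is cyclic.

If $G$ is not itself cyclic, then near $x$ the group $G^+$ is a non-trivial group of rotations about an arc $J$. Each element of $G\setminus G^+$ is locally linear with a non-isolated fixed point, and hence is a reflection. It preserves $J$ and fixes two of its points, so it fixes $J$ pointwise.

The quotient by $G^+$ of a neighbourhood of $x$ is a manifold in which $J$ is flat. On it, $G/G^+$ acts by an involution whose fixed point set $S$ is, by (T1), a surface containing $J$. This surface is locally flat off $J$, and the involution interchanges its sides. A small loop in the complement of $S$ has linking number zero with $J$, so it contracts in a small set missing $J$. Fold this contraction to one side of $S$ by the involution, and push it off $S\setminus J$ along a collar. By (T3), $S$ is locally flat.

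By the Schoenflies theorem in $S$, there is a chart in which the involution is a linear reflection and $J$ is a line in its mirror. Lifting this chart to the cyclic branched covering makes $G$ linear near $x$.

\emph{Case 2: $x$ is isolated in $\Fix(G)$.} Apply Case 1 to all subgroups for which $x$ is not an isolated fixed point. We see that, at each point of a punctured neighbourhood of $x$, the stabilizer is locally linear and fixes a line. The orbit space of this punctured neighbourhood is thus a $3$-manifold, possibly with boundary, in which the axes of rotation form a locally flat $1$-manifold. Triangulate it with this $1$-manifold as a subcomplex \cite{Bing54}, and lift the triangulation. Piecewise linear actions of finite groups on $3$-manifolds are smooth in a compatible smooth structure \cite{Lange}. After a conjugation as in the proof of Proposition \ref{prop:flat}, the action is therefore smooth on a punctured neighbourhood of $x$.

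The proof of Lemma \ref{lem:ball} uses smoothness only away from $y$. It now gives invariant smooth balls $B_1\supset B_2\supset\cdots$ shrinking to $x$, with disjoint boundaries. By (T5), the action on each $B_k\setminus\interior B_{k+1}$ is a product. So the action on $B_1$ is the cone over an orthogonal action on $\bS^2$, and hence is linear.

Thus $G$ is conjugate to a smooth group. The statement about $\bS^3$ follows from (T5). \qed

\section{Bing's involution with slow twists}\label{sec:twist}

Assume now that \eqref{eq:C} fails. It still fails for $\Phi(t)+t^2$, because $\sum_k\min\{4^k/\Phi(2^k),1\}=\infty$. So we may assume that $\Phi(t)\ge t^2$.

\subsection{The profile of a twist}

The next lemma expresses the familiar fact that a point of the plane has zero capacity.

\begin{lemma}\label{lem:cap}
For all $L,\eps>0$ there is a smooth radial function $u\colon\R^2\to[0,1]$, supported in $B(0,\eps)$ and equal to $1$ near $0$, such that $\int_{\operatorname{spt}u}\Phi\bigl(L(1+|\nabla u|)\bigr)<\eps$.
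\end{lemma}

\begin{proof}
The numbers $a_k=4^k/\Phi(5L2^k)$ have infinite sum. Choose $0\le k_0\le k_1$ such that $2^{-k_0}<\eps$ and $S=\sum_{k=k_0}^{k_1}a_k>\pi/\eps$. Put $r_k=2^{-k}a_k/S\le2^{-k_0}$. Let $\chi\colon\R^2\to[0,1]$ be smooth and radial, supported in $B^2$ and equal to $1$ near $0$, with $|\nabla\chi|\le2$. Define
\[
u(x)=\sum_{k=k_0}^{k_1}2^kr_k\,\chi(x/r_k).
\]
Then $u=1$ near $0$. If $k$ is the largest index with $|x|\le r_k$, then $1+|\nabla u(x)|\le5\cdot2^k$. So the integral is at most $\sum_k\pi r_k^2\,\Phi(5L2^k)=\pi/S$.
\end{proof}

\subsection{The model}

Let $\bT=\bar B^2\times\R/4\Z$, with $\bar B^2\subset\mathbb C$. Depending on the desired orientation type, let
\[
R(x,s)=(x,-s)\qquad\text{or}\qquad R(x,s)=(\bar x,-s).
\]
In the first case let $\beta\equiv\pi/2$. In the second let $\beta$ be a smooth odd function equal to $\pi/2$ on $[\frac13,1]$. The circles
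\[
K_0=\bigl\{(\tfrac12\sin\vartheta,\ \tfrac32\cos\vartheta)\bigr\},\qquad
K_1=\bigl\{(\tfrac12e^{i\beta(\cos\vartheta)}\sin\vartheta,\ 2+\tfrac32\cos\vartheta)\bigr\}
\]
are disjoint, and $R$ acts on each of them as the reflection $\vartheta\mapsto\pi-\vartheta$. Their projections to $\R/4\Z$ overlap in $I_0=[\frac12,\frac32]$ and $I_1=[\frac52,\frac72]$. Over these intervals the circles lie in perpendicular planes and clasp. Thus in the universal cover of $\bT$ they lift to an infinite chain in which consecutive circles have linking number $\pm1$.

A \emph{symmetric tube} of a smooth involution $f$ of $\bS^3$ is a smooth embedding $\tau\colon\bT\to\bS^3$ with $f\circ\tau=\tau\circ R$. Let $f_0$ be the orthogonal involution of $\bS^3$ with fixed point set $\bS^2$ or $\bS^1$, according to the choice of $R$. Let $f$ be smoothly conjugate to $f_0$. By the equivariant tubular neighbourhood theorem, every smooth circle on which $f$ acts as a reflection is the core of arbitrarily thin symmetric tubes.

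\subsection{The inductive step}

Start with $f_0$ and any symmetric tube $\tau_\emptyset$ of $f_0$. Suppose that we have a smooth conjugate $f_k$ of $f_0$ and symmetric tubes $\tau_w$ of $f_k$, indexed by the words $w\in\{0,1\}^k$, with disjoint images $T_w$.

For each $w$ choose an orientation-preserving diffeomorphism $\phi$ of $\R/4\Z$, as specified in \S\ref{sec:shrink}, and a smooth isotopy $(\phi_\lambda)_{\lambda\in[0,1]}$ from $\id$ to $\phi$. With $u$ as in Lemma \ref{lem:cap}, define the twist
\[
\theta_w(x,s)=(x,\phi_{u(x)}(s)).
\]
Let $f_{k+1}=\tau_w\theta_wR\,\theta_w^{-1}\tau_w^{-1}$ on $T_w$, and $f_{k+1}=f_k$ elsewhere. This is a smooth conjugate of $f_k$. Since $u$ is radial, the second coordinate of $\theta_wR\theta_w^{-1}(x,s)$ is $\phi_{u(x)}\bigl(-\phi_{u(x)}^{-1}(s)\bigr)$, and the first is that of $R(x,s)$. Consequently
\[
|Df_{k+1}(\tau_w(x,s))|\le L(1+|\nabla u(x)|),
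\]
where $L$ depends on $\tau_w$ and on the isotopy, but not on $u$. Moreover, $f_{k+1}=f_k$ at $\tau_w(x,s)$ when $x\notin\operatorname{spt}u$. By Lemma \ref{lem:cap}, we can choose the functions $u$ so that
\begin{equation}\label{eq:energy}
\int_{\bS^3}\Phi(|Df_{k+1}|)\le\int_{\bS^3}\Phi(|Df_k|)+2^{-k}.
\end{equation}

Next take $r>0$ so small that $u=1$ on $B(0,r)$. On each of the circles
\[
K_{wi}=\{\tau_w(rx,\phi(s)):(x,s)\in K_i\},\qquad i=0,1,
\]
the map $f_{k+1}$ acts as a reflection. Let $\tau_{w0}$ and $\tau_{w1}$ be symmetric tubes of $f_{k+1}$ around them, with disjoint images in $\interior T_w$ of volume at most $4^{-k}$. We remain free to decrease $r$, and then the thickness of the new tubes.

\subsection{Shrinking}\label{sec:shrink}

We choose the maps $\phi$ by Bing's method \cite{Bing}. Fix disjoint closed balls $A,B\subset\bS^3$. For a circle $K$, let $2m(K)$ be the number of components of $K\setminus(A\cup B)$ which join $A$ to $B$. This number is finite and even, and it is zero exactly when $K$ misses $A$ or $B$.

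Let $K$ be the core of $T_w$, parametrized by $\R/4\Z$, and let $m=m(K)$. If $m=0$, then $m(K_{wi})=0$ for any $\phi$ and small $r$. If $m\ge1$, pick points $s_1,\dots,s_{2m}$ in cyclic order, one in each of these components. Each closed arc between consecutive points misses $A$ or $B$. Let $\phi$ map $I_0$ and $I_1$ into the components containing $s_m$ and $s_{2m}$, respectively.

Then $K_{wi}$ passes twice over $m-1$ of the remaining points $s_j$, and not at all over the others. For small $r$, these $2(m-1)$ passages cut $K_{wi}$ into closed arcs, each of which misses $A$ or $B$. If $m=1$, the whole circle misses $A$ or $B$. Hence $m(K_{wi})\le m-1$.

After finitely many steps all cores have $m=0$. We then take the tubes so thin that none meets both $A$ and $B$, and this persists in all later generations. We treat in this way, one after another, all pairs of disjoint closed balls with rational radii and centres in a countable dense set. By compactness,
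\begin{equation}\label{eq:diam}
\max_{w\in\{0,1\}^k}\operatorname{diam}T_w\to0\qquad\text{as }k\to\infty .
\end{equation}

\section{Proofs of Theorems \ref{thm:wild} and \ref{thm:main}}

\begin{proof}[Proof of Theorem \ref{thm:wild}]
We use the construction of Section \ref{sec:twist}. Let $X_k$ be the union of the tubes of generation $k$, and let $X=\bigcap_kX_k$. For $l\ge k$, the map $f_l$ agrees with $f_k$ outside $X_k$ and preserves each tube of generation $k$. By \eqref{eq:diam}, the maps $f_k$ converge uniformly to an involution $f$ of the same orientation type as $f_0$. This involution fixes the Cantor set $X$ pointwise.

By \eqref{eq:energy} and $\Phi(t)\ge t^2$, the sequence $(f_k)$ is bounded in $W^{1,2}$, so $f\in W^{1,2}$. The set $X$ has measure zero, and near each point outside $X$ the sequence is eventually constant. Fatou's lemma therefore gives $\Phi(|Df|)\in L^1$.

It remains to show that $f$ is wild. We claim that the three boundary tori of $T_w\setminus\interior(T_{w0}\cup T_{w1})$ are incompressible in this manifold. A compressing disc for $\partial T_w$ would be meridional. Its lift to the universal cover of $T_w$ would separate two consecutive circles of the lifted chain, although they are linked. A compressing disc for $\partial T_{wi}$ would lift to a disc which misses the chain. Its boundary would have linking number zero both with the core of the lifted tube on which it lies and with a neighbouring circle. So it would be null-homologous on the torus, which is again impossible.

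By the loop theorem and van Kampen's theorem, $\pi_1(\partial T_\emptyset)$ injects into $\pi_1(T_\emptyset\setminus\interior X_k)$ for every $k\ge1$. Thus the meridian of $T_\emptyset$ is not null-homotopic in $T_\emptyset\setminus X$.

Suppose that $f$ is tame. Then $X$ is a compact totally disconnected subset of a flat sphere or circle. Hence it is covered by the interiors of finitely many disjoint closed $3$-cells in $\interior T_\emptyset$. The boundaries of these cells are simply connected, so a null-homotopy of the meridian in $T_\emptyset$ can be moved off $X$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Theorem \ref{thm:wild} with $\Phi(t)=1+t^2$ gives wild involutions of both orientation types in $W^{1,2}$, and hence in $W^{1,p}$ for all $p\le2$. If $p>2$, an involution $f\in W^{1,p}$ belongs to $W^{1,\Phi}$ for $\Phi(t)=1+t^{\min\{p,3\}}$, and this function satisfies \eqref{eq:C}. By Theorem \ref{thm:tame}, applied to the group $\{\id,f\}$, the involution is conjugate to an orthogonal map. It is therefore tame.
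\end{proof}

\begin{thebibliography}{99}

\bibitem{Bing} R.~H. Bing, A homeomorphism between the $3$-sphere and the sum of two solid horned spheres, \emph{Ann. of Math.} 56 (1952), 354--362.

\bibitem{Bing54} R.~H. Bing, Locally tame sets are tame, \emph{Ann. of Math.} 59 (1954), 145--158.

\bibitem{Bing61} R.~H. Bing, A surface is tame if its complement is $1$-ULC, \emph{Trans. Amer. Math. Soc.} 101 (1961), 294--305.

\bibitem{Calderon} A.~P. Calder\'on, On the differentiability of absolutely continuous functions, \emph{Riv. Mat. Univ. Parma} 2 (1951), 203--213.

\bibitem{Cannon} J.~W. Cannon, ULC properties in neighbourhoods of embedded surfaces and curves in $E^3$, \emph{Canad. J. Math.} 25 (1973), 31--73.

\bibitem{DPT} G.~C. David, P.~Pankka, and J.~T. Tyson, The Heinonen--Semmes problems after thirty years, arXiv:2510.19179.

\bibitem{DL} J.~Dinkelbach and B.~Leeb, Equivariant Ricci flow with surgery and applications to finite group actions on geometric $3$-manifolds, \emph{Geom. Topol.} 13 (2009), 1129--1173.

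\bibitem{Dunwoody} M.~J. Dunwoody, An equivariant sphere theorem, \emph{Bull. London Math. Soc.} 17 (1985), 437--448.

\bibitem{FSk} M.~H. Freedman and R.~Skora, Strange actions of groups on spheres, \emph{J. Differential Geom.} 25 (1987), 75--98.

\bibitem{FS} M.~Freedman and M.~Starbird, The geometry of the Bing involution, arXiv:2209.07597.

\bibitem{Grillet} L.~Grillet, Smoothing finite-order bilipschitz homeomorphisms of $3$-manifolds, arXiv:2202.07294.

\bibitem{HS} J.~Heinonen and S.~Semmes, Thirty-three yes or no questions about mappings, measures, and metrics, \emph{Conform. Geom. Dyn.} 1 (1997), 1--12.

\bibitem{Hempel} J.~Hempel, \emph{$3$-Manifolds}, Princeton University Press, 1976.

\bibitem{KL} S.~Kwasik and K.~B. Lee, Locally linear actions on $3$-manifolds, \emph{Math. Proc. Cambridge Philos. Soc.} 104 (1988), 253--260.

\bibitem{Lange} C.~Lange, Equivariant smoothing of piecewise linear manifolds, arXiv:1507.02395.

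\bibitem{MY80} W.~H. Meeks III and S.-T. Yau, Topology of three-dimensional manifolds and the embedding problems in minimal surface theory, \emph{Ann. of Math.} 112 (1980), 441--484.

\bibitem{MY81} W.~H. Meeks III and S.-T. Yau, The equivariant Dehn's lemma and loop theorem, \emph{Comment. Math. Helv.} 56 (1981), 225--239.

\bibitem{MY82} W.~H. Meeks III and S.-T. Yau, The classical Plateau problem and the topology of three-dimensional manifolds, \emph{Topology} 21 (1982), 409--442.

\bibitem{MoiseBook} E.~E. Moise, \emph{Geometric topology in dimensions $2$ and $3$}, Springer, 1977.

\bibitem{Moise} E.~E. Moise, Statically tame periodic homeomorphisms of compact connected $3$-manifolds. II, \emph{Trans. Amer. Math. Soc.} 259 (1980), 255--280.

\bibitem{MZ} D.~Montgomery and L.~Zippin, Examples of transformation groups, \emph{Proc. Amer. Math. Soc.} 5 (1954), 460--465.

\bibitem{Nicholson} V.~Nicholson, $1$-FLG complexes are tame in $3$-manifolds, \emph{General Topology and Appl.} 2 (1972), 277--285.

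\bibitem{OP} J.~Onninen and P.~Pankka, Bing meets Sobolev, arXiv:1908.09193.

\bibitem{Pardon} J.~Pardon, Smoothing finite group actions on three-manifolds, \emph{Duke Math. J.} 170 (2021), 1043--1084.

\bibitem{Semmes} S.~Semmes, Good metric spaces without good parameterizations, \emph{Rev. Mat. Iberoamericana} 12 (1996), 187--275.

\bibitem{Smith} P.~A. Smith, Transformations of finite period. II, \emph{Ann. of Math.} 40 (1939), 690--711.

\end{thebibliography}

\end{document}
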